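\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cona}[thm]{The generalized Auslander conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\s}{span}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Lm}{\mathfrak{m}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\lvert#1\rvert}
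\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ov}{\overline}

\begin{document}

\title[The Auslander conjecture in dimension seven]{The Auslander conjecture for affine and NIL-affine crystallographic groups in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a connected, simply connected nilpotent Lie group of dimension at most $7$. We prove that every subgroup of $\Aff(N)=N\rtimes\Aut(N)$ which acts properly discontinuously and cocompactly on $N$ is virtually polycyclic. For $N=\R^7$ this is the classical Auslander conjecture in dimension $7$. In particular, no crystallographic subgroup of $\Aff(\R^7)$ has a linear part which is Zariski dense in $\SO(4,3)$ or in $G_2$.
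\end{abstract}

\maketitle

\section{Introduction}

An action is called \emph{crystallographic} if it is properly discontinuous and cocompact. By Bieberbach's first theorem, a crystallographic group of Euclidean isometries is virtually abelian. The search for a similar description of the crystallographic subgroups of $\Aff(\R^n)$ has centred on two problems.
\begin{itemize}
\item Auslander's conjecture \cite{AUS} says that all such groups are virtually polycyclic.
\item Milnor's question \cite{MIL} asks whether all torsionfree virtually polycyclic groups occur.
\end{itemize}
Benoist \cite{BE1} showed that the answer to Milnor's question is no. The answer changes if $\R^n$ is replaced by a connected, simply connected nilpotent Lie group $N$, on which $\Aff(N)=N\rtimes\Aut(N)$ acts by $(n,\al)\cdot m=n\al(m)$. Dekimpe \cite{DE} and Baues \cite{BAU} proved that every torsionfree virtually polycyclic group is a crystallographic subgroup of some $\Aff(N)$. The converse was proposed by Burde, Dekimpe and Deschamps \cite{BDD}.

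\begin{cona}
Every crystallographic subgroup of $\Aff(N)$ is virtually polycyclic.
\end{cona}

For $N=\R^n$ this was proved by Fried and Goldman \cite{FG} for $n\le3$, by Tomanov \cite{TO} for $n\le5$, and by Abels, Margulis and Soifer \cite{AMS3} for $n\le6$. For general $N$ it was proved in \cite{BDD} for $\dim N\le5$, and by Dekimpe and Petrosyan \cite{DP} for $\dim N\le6$, in both cases using the abelian case. Dimension $7$ has been open even for abelian $N$. Abels, Margulis and Soifer single out the linear parts $\SO(4,3)$ and $G_2$ as the essential problems there. For $\SO(4,3)$ proper discontinuity alone gives no contradiction, since properly discontinuous free groups with Zariski dense linear part exist \cite{AMS1}.

We prove the conjecture for all $N$ with $\dim N\le7$, abelian or not (Theorem \ref{main}). The proof does not assume the result of \cite{AMS3}. It does not settle any dimension beyond $7$.

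The reductions of \cite{DP}, recalled in Section \ref{alg}, leave a finite list of Levi factors. In Section \ref{crit} we exclude most of them by violating proper discontinuity, with variants of the methods of \cite{MA1,AMS1,AMS2,AMS3,BDD}. Three Levi factors need more: $\SO(4,3)$, $G_2$, and $\SO(3,3)$ acting on $\R^{3,3}\oplus\R$. For them, proper discontinuity yields only sign conditions. In Sections \ref{s33} and \ref{s43} we show that these conditions are incompatible with the fact that a large sphere in $\R^7$ has degree one around the origin. This topological step is the main new ingredient. The idea of testing Margulis signs on the elements met along a ray is due to Abels, Margulis and Soifer \cite{AMS2,AMS3}.

\section{Algebraic crystallographic actions}\label{alg}

Algebraic groups are real and linear. We write $G=U\rtimes L$, with $U$ the unipotent radical and $L$ reductive, and call $S=[L,L]$ the \emph{Levi factor}. It will be named only up to local isomorphism. We consider the spaces $X=U/U_0$, where $U_0$ is a connected $L$-invariant subgroup of $U$. We denote by $T$ the tangent space of $X$ at the base point, as an $L$-module. The action of $\Aff(N)$ on $N$ is an example.

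Passing to finite index, we always assume that our groups $\Gamma$ are torsionfree and lie in the topological identity component of their Zariski closure. \emph{Generic} means belonging to a suitable non-empty Zariski open set. The linear part of an affine map $g$ is $\ell(g)$.

Refine a $G$-invariant central series of $U$ so that its quotients are irreducible $L$-modules, and divide $X$ by its terms. Omitting repetitions, we get a $G$-equivariant tower
\begin{equation}\label{tower}
X=X_r\to X_{r-1}\to\dots\to X_0=\{\mathrm{pt}\}
\end{equation}
with the following property. For each $i$, a connected normal subgroup $U_i\subseteq U$ of $G$ acts on $X_i$ through a vector group $V_i$. This action commutes with $U$ and is simply transitive on the fibres of $X_i\to X_{i-1}$. We have $T\cong\bigoplus V_i$.

\begin{thm}[{\cite[Section 2 and Theorem A]{DP}}; see also \cite{TO}]\label{dp}
Let $\Gamma$ be Zariski dense in $G$. Suppose that $G$ acts algebraically on a contractible algebraic manifold $X$, that $L$ fixes a point, and that $\Gamma$ acts crystallographically.
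\begin{enumerate}
\item[(a)] $U$ is transitive, so $X=U/U_0$. If $G$ is faithful on $X$, then $L$ is faithful on $T$.
\item[(b)] Let $\Delta$ be a solvable normal subgroup of $\Gamma$, with Zariski closure $D$. The unipotent radical of $D$ is simply transitive on each $D$-orbit. The quotient $D\backslash X$ is again of the form $U/U_0'$, and $\Gamma/\Delta$ acts crystallographically on it.
\item[(c)] The image of $\Gamma$ in $G/\Rad G$ is discrete.
\item[(d)] If all simple factors of $S$ have real rank at most $1$, then $\Gamma$ is virtually polycyclic.
\end{enumerate}
\end{thm}

\begin{defi}
In this situation we call $\Gamma$ \emph{reduced} if $\Gamma\ne1$, $\Gamma\cap\Rad G=1$, and $G$ is faithful on $X$.
\end{defi}

Let $d(S)$ be the dimension of the symmetric space of $S$.

\begin{lem}\label{red}
Let $\Gamma$ be reduced. Then every element of $L$ has the eigenvalue $1$ on $T$, some simple factor of $S$ has real rank at least $2$, and $\dim X<d(S)$.
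\end{lem}

\begin{proof}
An element which has the eigenvalue $1$ on none of the $V_i$ fixes a point of each $X_i$, by induction. So no element of $\Gamma$ is of this kind, and the first claim follows by Zariski density. The second is Theorem \ref{dp}(d).

By (c), $\Gamma$ acts freely and properly on the symmetric space. Hence $\dim X=\operatorname{cd}\Gamma\le d(S)$, and in case of equality the action is cocompact. Then $\Gamma$ has a subgroup $\Gamma_1$ isomorphic to an irreducible lattice in a semisimple group of real rank at least $2$. By Margulis' theorem \cite[Chapter IX]{MA2}, $H^1(\Gamma_1,V)=0$ for every finite-dimensional real module $V$. So $\Gamma_1$ fixes a point of each $X_i$, which is absurd for $i=r$.
\end{proof}

The group $\Gamma'=[\Gamma,\Gamma]$ projects to a Zariski dense subgroup of $S$. We call an element \emph{loxodromic} if its Jordan projection lies in the open Weyl chamber of $S$. Its image in $S$ is then semisimple. We will use the following theorem of Benoist \cite{BE2}. The closed cone spanned by the Jordan projections of a Zariski dense subgroup is convex and has non-empty interior. Moreover, every open cone meeting it contains the Jordan projections of a Zariski dense set of loxodromic elements.

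For a linear map $g$ of $V$ we write $V=V^+(g)\oplus V^0(g)\oplus V^-(g)$, according as the eigenvalues have modulus $>1$, $=1$ or $<1$. We put $V^{\ge}(g)=V^+(g)\oplus V^0(g)$.

Finally we recall the orientation conventions behind the Margulis sign \cite{MA1,AMS1}. Write $\R^{q+1,q}=V_+\oplus V_-$ as an orthogonal sum of an oriented positive and an oriented negative subspace. Let $J=\pm1$ on $V_\pm$. Norms and transposes refer to the Euclidean product $(v,w)=\ip{v}{Jw}$. For a linear map $M\colon V_-\to V_+$, let $c(M)\in V_+$ be the vector product of its $q$ columns.

A maximal isotropic subspace $E$ is the graph of an isometric embedding $M$, and we put $c(E)=c(M)$. Then $E^\perp=E\oplus\R c(E)$. By connectedness, $g\in\SO^\circ(q+1,q)$ maps $c(E)+E$ onto $c(gE)+gE$. If $E$ and $F$ are \emph{transverse}, that is $E\cap F=0$, let $x(E,F)$ be the unique vector of $c(E)+E$ orthogonal to $F$. The stabilizer of $E$ moves $F$ to the graph of $-M$, whence
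\begin{equation}\label{sym}
x(F,E)=(-1)^q\,x(E,F).
\end{equation}

\section{Subgroups not acting properly discontinuously}\label{crit}

Our first criterion adapts those of \cite{AMS1} and \cite[Section 2]{BDD} to a tower \eqref{tower}. The $V_i$ need not be irreducible here. Let $g=g_eg_hg_u$ be the decomposition of $g$ into commuting elliptic, hyperbolic and unipotent parts.

\begin{lem}\label{pair}
Let $g_1,g_2\in G$ generate a group acting properly discontinuously on $X$. Suppose that there is an index $m$ such that:
\begin{enumerate}
\item[(i)] $V_i=V_i^{\ge}(g_1)+V_i^{\ge}(g_2)$ for $i\le m$, and $V_i=V_i^+(g_1)+V_i^+(g_2)$ for $i>m$;
\item[(ii)] for $\nu=1,2$, the element $g_{\nu,u}$ lies in $U$ and moves all fixed points of $g_{\nu,h}$ in $X_m$ by the same vector $t_\nu\in V_m$;
\item[(iii)] $t_1-t_2\in V_m^+(g_1)+V_m^+(g_2)$.
\end{enumerate}
Then $g_1^a=g_2^a$ for some $a>0$.
\end{lem}

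\begin{proof}
Let $U^+_\nu$ and $U^0_\nu$ be the subgroups of $U$ expanded and centralized by $g_{\nu,h}$. Their intersections with $U_i$ map onto $V_i^+(g_\nu)$ and $V_i^0(g_\nu)$. Consider curves
\[
c_\nu(s)=n_\nu(s)\,g_{\nu,u}^{\,s}\,x_\nu\qquad(s\in\R),
\]
where $x_\nu$ is fixed by $g_{\nu,h}$ and $n_\nu$ is a polynomial curve in $U_\nu^+$. Fixed points exist because $g_{\nu,h}$ is conjugate into $L$. Starting from $n_\nu=1$, we arrange by induction that $c_1=c_2$ in $X_i$, with $n_\nu$ constant as long as $i<m$.

Suppose that the curves agree in $X_{i-1}$. In $X_i$ they differ by a polynomial curve $v(s)\in V_i$. By (ii), $v$ is constant if $i<m$, and $v(s)=v(0)+s(t_1-t_2)$ if $i=m$. By (i) and (iii), $v$ is in all cases a sum of polynomial curves in the $V_i^+(g_\nu)$ and of constants in the $V_i^0(g_\nu)$. Lift the former to $U_i\cap U^+_\nu$ and absorb them in $n_\nu$. Lift the latter to $U_i\cap U_\nu^0$ and absorb them in $x_\nu$. Then the curves agree in $X_i$.

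Now $c_1=c_2$ in $X$. The points
\[
g_\nu^{-k}c_\nu(k)=\bigl(g_\nu^{-k}n_\nu(k)g_\nu^k\bigr)\,g_{\nu,e}^{-k}x_\nu\qquad(k\ge0)
\]
are bounded, since the contraction is exponential and $n_\nu$ is polynomial. So there are only finitely many distinct elements $g_2^{-k}g_1^k$.
\end{proof}

\begin{prop}\label{easy}
Let $\Gamma$ be Zariski dense in $G$. It does not act properly discontinuously on $X$ in the following cases.
\begin{enumerate}
\item[(a)] $T=T'\oplus\one$, where $\one$ is the trivial one-dimensional $S$-module and $T'$ is the sum of the standard modules of the factors of $S$. Here $S$ is one of $\SL_d(\R)$, $\Sp_{2d}(\R)$, $\SL_3(\C)$, or the product of one of these with $\SL_2(\R)$, or $\SL_3(\R)\times\SL_3(\R)$.
\item[(b)] $S=\SO(3,2)$ and $T=\R^{3,2}$, or $S=\SO(3,2)\times\SL_2(\R)$ and $T=\R^{3,2}\oplus\R^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V_m$ be the summand $\one$, respectively $\R^{3,2}$. Choose a loxodromic $g\in\Gamma'$ with $V_i^0(g)=0$ and $2\dim V_i^+(g)\ge\dim V_i$ for $i\ne m$. This is possible by Benoist's theorem, after replacing $g$ by $g^{-1}$ if necessary. For $\SL_3\times\SL_3$ we also use that the cone is invariant under the opposition involution. It therefore has an interior point at which both middle exponents vanish, and near it both can be made positive.

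For generic $\de\in\Gamma'$ we have $V_i=V_i^+(g)+\de V_i^+(g)$ for $i\ne m$. In case (b), also $V_m^+(g)$ and $\de V_m^+(g)$ are transverse. The fixed points of $g_h$ in $X_m$ form a line, which $g_u$ translates by some $t$. In case (a) we have $\de t=t$. In case (b) we have $t-\de t\in V_m^+(g)+\de V_m^+(g)$, by \eqref{sym} with $q=2$. If the action were properly discontinuous, Lemma \ref{pair} for $g$ and $\de g\de^{-1}$ would show that $\de$ commutes with a power of $g$. But $\de$ does not preserve all the $V_i^+(g)$.
\end{proof}

In the rest of this section $X=V$ is an affine space, and $G\subseteq\Aff(V)$ is the Zariski closure of $\Gamma$.

Suppose that the $S$-module $V$ is the sum of a trivial module and of one irreducible module $\ov V$ without zero weight. Choose $\ell(G)$-invariant subspaces $V'\subset V''$ with $V''/V'\cong\ov V$, and an origin fixed by $S$. The last term $G_\infty$ of the derived series of $G$ is generated by the conjugates of $S$. A term $\Gamma_\infty$ of the derived series of $\Gamma$ is Zariski dense in it. Since $S$ acts trivially on $V'$ and on the affine space $V/V''$, so does $G_\infty$. Thus $G_\infty$ preserves $V''$ and commutes with the translations in $V'$. If $g\in\Gamma_\infty$ does not have the eigenvalue $1$ on $\ov V$, then in suitable affine coordinates on $V''\cong\ov V\times V'$
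\begin{equation}\label{normal}
g(x,s)=(Dx,\,s+t).
\end{equation}
The next statement is essentially \cite[Propositions 2.9 and 2.10]{AMS3}.

\begin{prop}\label{central}
In this situation let $\ov V$ be the standard module of $S=\SL_d(\R)$, $\Sp_4(\R)$ or $\SO(4,2)$. Then $\Gamma$ does not act properly discontinuously.
\end{prop}

\begin{proof}
Take a loxodromic $g\in\Gamma_\infty$ of the form \eqref{normal} with $2\dim\ov V^{\ge}(g)\ge\dim\ov V$. For generic $\de\in\Gamma_\infty$ we have $\ov V=\ov V^{\ge}(g)+\de\ov V^{\ge}(g)$ and $\de\ov V^+(g)\ne\ov V^+(g)$. On $V''$, both $g$ and $\de g\de^{-1}$ have the translation by $t$ as unipotent part. Apply Lemma \ref{pair} with $m=2$ to the tower $V''\to\ov V\to\{\mathrm{pt}\}$ and the group generated by $G_\infty$ and the translations of $V''$.
\end{proof}

\begin{lem}\label{dense}
Let $\pi$ be a homomorphism from a linear group $\Gamma$ onto a dense subgroup of a connected Lie group. Then $\pi^{-1}(O)$ is Zariski dense in $\Gamma$ for every non-empty open set $O$.
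\end{lem}

\begin{proof}
As $O$ shrinks through the symmetric neighbourhoods of $1$, the Zariski closures of $\pi^{-1}(O)$ become equal to a fixed set $Z$. This set is closed under products and inverses. Each such $\pi^{-1}(O)$ generates $\Gamma$, so $Z\supseteq\Gamma$. The general case follows by translation.
\end{proof}

For $S_1=\SL_3(\R)$ the following is the hardest case of \cite{AMS3}. The proof given here is different and covers dimension $7$ as well.

\begin{prop}\label{so21}
There is no reduced $\Gamma\subseteq\Aff(V)$ with $S=\SO(2,1)\times S_1$ and $V\cong\R^{2,1}\oplus\R^d$, where $\R^d$ is the standard module of $S_1=\SL_3(\R)$, $\SL_4(\R)$ or $\Sp_4(\R)$.
\end{prop}

\begin{proof}
By the eigenvalue condition of Lemma \ref{red}, $\Gamma$ acts on the composition factor $\R^{2,1}$ through a homomorphism $\pi\colon\Gamma\to\SO^\circ(2,1)$. A non-trivial kernel would have a Zariski closure with Levi factor $S_1$, contrary to Proposition \ref{central}. So $\pi$ is injective. As $\operatorname{cd}\Gamma>2$, its image is not discrete. Being Zariski dense, it is dense, and so is $\pi(\Gamma')$.

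By Lemma \ref{dense} there is a $g\in\Gamma'$ such that $\pi(g)$ is elliptic and $D=\ell(g)$ has distinct eigenvalues. Choose the origin so that $gx=Dx+t$ with $Dt=t\ne0$. Let $V=\R^{2,1}\oplus\R^d$ be the $D$-invariant splitting. One of the two summands is $\ell(\Gamma)$-invariant, and $t\in\R^{2,1}\subseteq V^0(g)$. Writing $x=x_++x_0+x_-$ according to the decomposition of $V$ under $g$, put
\begin{align*}
\Psi_k(x,y)&=(D^{-k}y_+-x_+)+(y_0-D^kx_0)+(y_--D^kx_-),\\
\Psi(x,y)&=-x_++(y_0-x_0)+y_-.
\end{align*}
Then $y=g^kx$ if and only if $\Psi_k(x,y)=kt$. Let $k\to\infty$ along a sequence for which $D^k\to1$ on $V^0(g)$. Then $\Psi_k\to\Psi$.

Among the loxodromic elements of $\Gamma'$ with no eigenvalue of modulus $1$ on $\R^d$, choose $h$ so that its expanding subspace in $\R^d$ has the largest dimension $r$. Then $2r\ge d$, and $r\ge\dim V^\pm(g)$ by Benoist's theorem. So there are $r$-dimensional subspaces $P_1\supseteq V^+(g)$ and $P_2\supseteq V^-(g)$ of $\R^d$ with $\Psi(P_1\times P_2)=\R^d$. For $\Sp_4(\R)$ they can be chosen Lagrangian.

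Let $h_1,h_2$ be generic conjugates of $h$ in $\Gamma'$, and let $E_1,E_2$ be their expanding lines in $\R^{2,1}$. Then $E_1\ne E_2$ and $t\notin E_1+E_2$. Moreover, for either order of $h_1$ and $h_2$, the map $\Psi$ sends $V^{\ge}(h_1)\times V^{\ge}(h_2)$ onto $V$, since this holds on both composition factors.

The element $h_\nu$ translates its axis by a vector $t_\nu\ne0$. Call the vectors of $\R_{>0}t_\nu+V^+(h_\nu)$ positive for $h_\nu$. Positivity can be read off in $V^{\ge}(h_\nu)/V^+(h_\nu)\cong E_\nu^\perp/E_\nu$. Write $t=e_1+e_2+2v$ with $e_\nu\in E_\nu$ and $v\in E_1^\perp\cap E_2^\perp$. By \eqref{sym} with $q=1$, we may order $h_1,h_2$ so that $-v$ is positive for $h_1$ and $v$ is positive for $h_2$. Lift $-e_1-v$ and $e_2+v$ to $V^{\ge}(h_1)$ and $V^{\ge}(h_2)$. If $\R^d$ is the invariant summand, correct the lifts by expanding vectors in $\R^d$. We obtain vectors $w_\nu$, positive for $h_\nu$, with $\Psi(w_1,w_2)=t$.

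By surjectivity there are points $x_k\in\operatorname{axis}(h_1)+V^+(h_1)$ and $y_k\in\operatorname{axis}(h_2)+V^+(h_2)$ with
\[
y_k=g^kx_k,\qquad (x_k,y_k)=k(w_1,w_2)+o(k).
\]
Hence $h_1^{-a_k}x_k$ and $h_2^{-b_k}y_k$ are bounded for suitable positive integers $a_k,b_k$ comparable with $k$. So the elements $h_2^{-b_k}g^kh_1^{a_k}$ form a finite set. But their images under $\pi$ are unbounded, because $\pi(g^k)\to1$ and $E_1\not\subset E_2^\perp$.
\end{proof}

If the second factor is compact, we can steer the translation part, in the spirit of \cite{AMS2}.

\begin{prop}\label{so3}
If $S=\SO(3)\times\SL_4(\R)$ and $V\cong\R^3\oplus\R^4$, then $\Gamma$ does not act properly discontinuously.
\end{prop}

\begin{proof}
Suppose it does. Take a loxodromic $g\in\Gamma'$ with no eigenvalue of modulus $1$ on $\R^4$, and write $V^\pm,V^0$ for its subspaces. We may assume that $gx=Dx+t$ with $Dt=t\in V^0\cong\R^3$ and $\abs t=1$. Let $Q_\de\in\SO(3)$ be the action of $\de\in\Gamma'$ on the factor $\R^3$. These rotations are dense in $\SO(3)$. By Lemma \ref{dense} there is a finite set $F\subset\Gamma'$ with two properties:
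\begin{itemize}
\item $V=\ell(\de)V^+\oplus V^0\oplus V^-$ for all $\de\in F$;
\item for each $p\in V^0$ some $\de\in F$ satisfies $(p,\,t+2Q_\de^{-1}t)\le-\abs p/2$.
\end{itemize}
One of $V^0$ and $V^+\oplus V^-$ is $\ell(\Gamma)$-invariant. In both cases, for $p\in V^0$, the $V^0$-component of $\ell(\de)p$ in the above splitting is $Q_\de p$.

Fix a large $k$. Let $\mathcal P$ be the set of affine subspaces
\[
P=\{w+p_0+p_-+\varphi(w)\mid w\in V^+\},
\]
where $p_0\in V^0$, $p_-\in V^-$ and $\varphi\in\Hom(V^+,V^0\oplus V^-)$ satisfy $\abs{p_0}\le18k$, $\abs{p_-}\le1$ and $\norm\varphi\le1$. Given $P$, choose $\de\in F$ for the vector $D^kp_0$, and put $\ga=g^{2k}\de g^k$.

The data of $g^kP$ are exponentially close to those of $D^kp_0+kt+V^+$. So $\de g^kP$ is a graph with bounded slope, with $V^-$-part $O(k)$ and with $V^0$-part $Q_\de(D^kp_0+kt)+O(1)$. The slope and the $V^-$-part of $\ga P$ are therefore exponentially small. Its $V^0$-part has norm
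\[
\abs{D^kp_0+k(t+2Q_\de^{-1}t)}+O(1)\le\bigl(\abs{p_0}^2-k\abs{p_0}+9k^2\bigr)^{1/2}+O(1)\le\sqrt{315}\,k+O(1).
\]
Thus $\ga P\in\mathcal P$. In the coordinate $w$, the map $\ga\colon P\to\ga P$ expands distances by a factor at least $2$. A point of $\ga P$ with $\abs w\le1$ comes from a point of $g^kP$ of norm $O(k)$, hence from a point of $P$ with $\abs w\le1$.

Iterating, we find products $\ga_m\cdots\ga_1$, each of which maps some point of a fixed compact set into that set. They expand by at least $2^m$, so infinitely many of them are distinct.
\end{proof}

\section{Subgroups of $\Aff(\R^7)$ with Levi factor $\SO(3,3)$}\label{s33}

From now on we use cocompactness directly. For a crystallographic group $\Gamma\subseteq\Aff(V)$, fix a continuous function $\chi\ge0$ with compact support such that $\sum_\ga\chi(\ga^{-1}y)=1$ for all $y$. Any two elements contributing to this sum at the same $y$ differ by right multiplication with an element of a fixed finite set.

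Fix also a $\Gamma$-invariant Riemannian metric. For $\eta\in V^*$ let $\abs\eta_y$ be its norm at $y$, and put $\norm\eta_y^2=\abs\eta_0^2+\abs\eta_y^2$.

\begin{lem}\label{degree}
Let $\dim V\ge2$ and let $y\mapsto\eta_y\in V^*$ be continuous. Suppose that there is a constant $C$ such that $\eta_y\ne0$ and $\eta_y(y)\ge-C\norm{\eta_y}_y$ for all large $y$. Then the $\eta_y$ span $V^*$.
\end{lem}

\begin{proof}
Write $\abs\eta_y^2=\eta(Q_y\eta)$ with $Q_y\colon V^*\to V$ positive definite, and put $\theta_y=(Q_0+Q_y)^{-1}y$. Then $\theta_y(y)=\norm{\theta_y}_y^2>0$ for $y\neq0$. So $\theta$ has degree $\pm1$ on spheres about $0$.

Suppose that $\norm{\theta_y}_y\le C$, and write $y=\ga p$ with $p$ in the support of $\chi$. Then $\ga$ maps the bounded point $p-\ell(\ga)^{-1}Q_y\theta_y$ to the bounded point $Q_0\theta_y$. This leaves finitely many $\ga$, so $y$ is bounded. Hence, for large $y$, the covector $\eta_y$ is not a negative multiple of $\theta_y$. On a large sphere $\eta$ is therefore homotopic to $\theta$ in $V^*\setminus0$, and it takes every direction.
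\end{proof}

\begin{prop}\label{so33}
There is no reduced $\Gamma\subseteq\Aff(\R^7)$ with $S=\SO(3,3)$ and $T=\R^{3,3}\oplus\one$.
\end{prop}

\begin{proof}
We use the notation of \eqref{normal}, with $\ov V=\R^{3,3}$. Fix a loxodromic $g\in\Gamma_\infty$ with eigenvalues $\mu_i^{\pm1}$ on $\ov V$, where $\mu_1>\mu_2>\mu_3=\mu>1$. Since $g$ has no fixed point, $V'$ is a line and $V=\ov V\times\R$, and we may assume that $t>0$. By Lemma \ref{red}, $G$ commutes with the translations in $V'$.

The unipotent radical of $G_\infty$ lies in the Heisenberg group of all maps
\[
(x,s)\mapsto(x+v,\,s+\psi(x)+a).
\]
It is the whole Heisenberg group. Otherwise its image in $\ov V\oplus\ov V^*$ would be zero or isomorphic to $\ov V$, which has no invariant alternating form. It would then be abelian, with no trivial summand because $G_\infty$ is perfect. But it contains the translation $g_u$.

\medskip
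\emph{Step 1: a sign condition.}
Let $e_{\pm i}$ be eigenvectors of $D$ for $\mu_i^{\pm1}$, with $\ip{e_i}{e_{-i}}=1$. Let $x_{\pm i}$ be the coordinates in this basis, and put $E^\pm=\s\{e_{\pm1},e_{\pm2},e_{\pm3}\}$. For generic $\de\in G$, the affine subspace $\de E^+$ of $\ov V$ is a graph over the coordinates $(x_3,x_{-2},x_{-1})$. Let $n^+$ be its direction vector with these coordinates equal to $(1,0,0)$. Since $n^+$ is isotropic, it lies in $E^+$. So on $\de E^+$ we have
\[
x_{-3}=b^+(\de)+(\text{a linear form in }x_{-1},x_{-2}),\qquad b^+(\de)=\ip{\de0}{n^+}.
\]
Let $\sigma^+(\de)$ be the derivative along $n^+$ of the coordinate $s$ on $\de(E^+\times0)$. Define $n^-,b^-,\sigma^-$ in the same way from $E^-$. We claim that for generic $\de_1,\de_2\in\Gamma$
\begin{equation}\label{det}
\Delta:=b^+(\de_2)\sigma^-(\de_1)-b^-(\de_1)\sigma^+(\de_2)\le0 .
\end{equation}

For large $m$ we look for $x\in\de_1E^-$ with $y=D^mx\in\de_2E^+$. This is a linear system in the six unknowns $x_1,x_2,\mu^{-m}x_{-3},y_{-1},y_{-2},\mu^{-m}y_3$. Since $\mu<\mu_2$, it converges to the non-singular system
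\[
x_1=x_2=y_{-1}=y_{-2}=0,\qquad\mu^{-m}x_{-3}=b^+(\de_2),\qquad\mu^{-m}y_3=b^-(\de_1).
\]
So there is a solution with $x=\mu^m(b^+(\de_2)n^-+o(1))$ and $y=\mu^m(b^-(\de_1)n^++o(1))$. It follows that $\de=\de_2^{-1}g^m\de_1$ maps a point $(x',0)$ to a point $(y',\zeta)$, where
\[
x'\in E^-,\quad y'\in E^+,\quad\abs{x'}+\abs{y'}=O(\mu^m),\quad\zeta=\mu^m(\Delta+o(1)).
\]

Suppose that $\Delta>0$, and put $K=\lfloor\zeta/t\rfloor$. For $m\le k\le K-m$, the element $g^{k-K}\de g^{-k}$ maps $(D^kx',0)$ to $(D^{k-K}y',\zeta-Kt)$. Both points are bounded independently of $m$ and $k$. As $K-2m\to\infty$, two of these elements coincide when $m$ is large. Then $\de$ commutes with a power of $g$, so on $\ov V$ it fixes $0$ and preserves $E^-$. This gives $x'=y'=0$. But $\Delta\ne0$ forces $\abs x+\abs y\to\infty$. This contradiction proves \eqref{det}.

The functions $b^+$ and $\sigma^+$ are linearly independent on the Heisenberg group, hence on $\Gamma$. If $b^+$ takes both signs on $\Gamma$, some positive combination of two values of $(b^+,\sigma^+)$ is therefore $(0,\sigma)$ with $\sigma\ne0$. By \eqref{det}, $\sigma b^-\ge0$ on $\Gamma$. The sign of $t$ plays no further role. So, replacing $g$ by $g^{-1}$ if necessary, we may assume that $\ep b^+\ge0$ wherever it is defined on $\Gamma$, for a fixed $\ep=\pm1$.

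\medskip
\emph{Step 2: an invariant cone.}
Identify $\ov V$ with $\ext^2\R^4$, so that $\de\in\Gamma$ has linear part $\la_\de\ext^2A_\de$ with $\la_\de>0$ and $A_\de\in\SL_4(\R)/\{\pm1\}$. Let $f_1,\dots,f_4$ be an eigenbasis of $A_g$, ordered by decreasing modulus. Passing to the dual of $\R^4$ if necessary, we may assume that $e_i=f_1\wedge f_{i+1}$ for $i=1,2,3$. Put
\[
p=f_1,\qquad P=f_4^*,\qquad Y_\de=A_\de(p\otimes P)A_\de^{-1}\in\mathfrak{sl}_4(\R).
\]
We claim that for all $\de\in\Gamma$
\begin{equation}\label{cone}
\tr(Y_1Y_\de)\ge0,\qquad\ep\ip{\de0}{p\wedge Y_\de p}\ge0 .
\end{equation}

With $A=A_\de$ and $\phi=\ip{\de0}{p\wedge Ap}$, the two expressions are $P(Ap)P(A^{-1}p)$ and $\ep\phi P(A^{-1}p)$. Let $\cO$ be the Zariski open set on which neither vanishes. There $n^+=p\wedge Ap/P(Ap)$, so that
\[
b^+(\de)=\frac{\phi}{P(Ap)},\qquad b^+(\de^{-1})=\frac{\phi}{\la_\de P(A^{-1}p)} .
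\]
These numbers have the sign $\ep$, which proves \eqref{cone} on $\Gamma\cap\cO$.

We reach the other elements by approximation. In \eqref{cone} the point $\de0$ may be replaced by any point of $\de E^+$. For generic $\de'\in\Gamma$, the subspace $\de'E^+$ meets $E^-$, so $g^m\de'E^+$ contains points tending to $0$. Also $Y_{g^m\de'}$ converges, after positive rescaling, to $\ep'Y_1$ for a sign $\ep'$ depending only on $\de'$. Hence the two expressions for $\de g^m\de'$ converge, after rescaling, to $\ep'$ times those for $\de$. Taking $\de\in\Gamma\cap\cO$ shows that $\ep'=1$. For arbitrary $\de$, choose $\de'$ with $\de\de'\in\cO$. The Zariski closure of $\langle g\rangle$ is connected, so $\de g^m\de'\in\cO$ for infinitely many $m>0$. This proves \eqref{cone}.

Let $\mathcal C$ be the closed convex cone spanned by the $Y_\de$. It is invariant under conjugation by the $A_\de$, and $\tr(YZ)\ge0$ for $Y,Z\in\mathcal C$. Choose $\de_1,\dots,\de_r\in\Gamma$ such that the $Y_{\de_j}$ span $\mathfrak{sl}_4(\R)$, and put $Y_0=\sum Y_{\de_j}$. Then $\tr(Y_0Z)\ge c\norm Z$ on $\mathcal C$ for some $c>0$. In particular, the norm is additive on $\mathcal C$ up to a bounded factor.

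\medskip
\emph{Step 3: the degree.}
Put $p_i=A_{\de_i}p$, and let $\eta^\ga_{ij}\in\ov V^*\subset V^*$ be the scalar product with $\ep\,p_i\wedge Y_{\ga\de_j}p_i$. Applying \eqref{cone} to $\de_i^{-1}\ga\de_j$ gives $\eta^\ga_{ij}(\ga\de_j0-\de_i0)\ge0$. Hence
\begin{equation}\label{terms}
\eta^\ga_{ij}(y)\ge-C\norm{\eta^\ga_{ij}}_y\qquad\text{if }\chi(\ga^{-1}y)>0 .
\end{equation}
Put $\eta_y=\sum_\ga\chi(\ga^{-1}y)\sum_{i,j}\eta^\ga_{ij}$. These covectors do not span $V^*$. By Lemma \ref{degree} and \eqref{terms}, it remains to show that, for large $y$, each term of $\eta_y$ has $\norm{\cdot}_y$-norm at most a constant times $\norm{\eta_y}_y$, and that $\eta_y\ne0$.

Fix $\ga$ with $\chi(\ga^{-1}y)>0$ and put $A=A_\ga$. By Theorem \ref{dp}(c), $A\to\infty$ as $y\to\infty$. Up to sign, $\eta_y$ is given by the bivector $w=\sum_ip_i\wedge AYA^{-1}p_i$. Here $Y$ is a convex combination of finitely many fixed conjugates $A_\de Y_0A_\de^{-1}$. In terms of skew matrices and of the positive definite matrix $Q=\sum p_ip_i^T$, we have
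\[
w=Q(AYA^{-1})^T-(AYA^{-1})Q,\qquad(\ext^2A^{-1})w=Q_AY^T-YQ_A,
\]
where $Q_A=A^{-1}Q(A^{-1})^T$. Up to bounded factors, $\abs{\eta_y}_0=\norm w$ and $\abs{\eta_y}_y=\la_\ga\norm{(\ext^2A^{-1})w}$. The corresponding norms of the individual terms are $O(\norm A\norm{A^{-1}})$ and $O(\la_\ga\norm{A^{-1}}^2)$. So it suffices to prove, for large $A$, that
\[
\norm w\ge c\norm A\norm{A^{-1}},\qquad\norm{(\ext^2A^{-1})w}\ge c\norm{A^{-1}}^2 .
\]

Pass to a sequence along which $Y$ converges, $A/\norm A\to B$ and $A^{-1}/\norm{A^{-1}}\to B'$. Then $BB'=B'B=0$. The matrices $BYB'$ and $B'Y_0B$ lie in $\mathcal C$. They are non-zero, by the almost additivity of the norm and because the $Y_{\de_j}$ span.

If the first estimate fails, $BYB'Q$ is symmetric. Then $BYB'$ is diagonalizable, although it is non-zero with square zero.

If the second estimate fails, $YB'QB'^T$ is symmetric. Then $Y$ preserves $\im(B'QB'^T)=\im B'$, so $BYB'=0$. This is again a contradiction.
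\end{proof}

\section{Subgroups of $\Aff(\R^7)$ with Levi factor $\SO(4,3)$ or $G_2$}\label{s43}

The aim of this section is the following result.

\begin{prop}\label{so43}
There is no reduced $\Gamma\subseteq\Aff(\R^{4,3})$ whose linear part is Zariski dense in $S=\SO(4,3)$ or in $S=G_2$.
\end{prop}

Assume that $\Gamma$ is such a group, and put $V=\R^{4,3}=V_+\oplus V_-$. We may assume that $S$ is stable under transposition. By Theorem \ref{dp}(c), $\ell$ is injective on $\Gamma$ and has discrete image.

Call $\ga\in\Gamma$ \emph{pseudohyperbolic} if $\dim V^+(\ga)=3$. Its Margulis invariant
\[
\al(\ga)=\ip{\ga v-v}{x(V^+(\ga),V^-(\ga))}
\]
does not depend on $v\in V$, and it is non-zero because $\ga$ has no fixed point. We use the opposite sign lemma (\cite{MA1,AMS1}; see also \cite[Section 2]{BDD}): two pseudohyperbolic elements with transverse expanding subspaces and invariants of opposite signs generate a group which does not act properly discontinuously.

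Let $\Lambda$ be the set of all $V^+(\ga)$ with $\ga\in\Gamma$ pseudohyperbolic. It is countable and $\Gamma$-invariant. It is Zariski dense in a compact $S$-orbit $\cI$ of isotropic $3$-planes. For $S=\SO(4,3)$, this orbit consists of all isotropic $3$-planes. Since $\cI$ contains transverse pairs, transversality can be achieved by conjugation in $\Gamma$. So all the $\al(\ga)$ have the same sign. We orient $V_+$ so that they are positive.

Fix an orthonormal basis $b_1,b_2,b_3$ of $V_-$. If $E$ is the graph of $M$, put $\hat E=\bigwedge_i(b_i+Mb_i)\in\ext^3V$. An element $A\in\SO^\circ(4,3)$ maps $\hat E$ to a positive multiple of $\widehat{AE}$. Define an alternating product $\ext^3V\times\ext^3V\to V$ by
\[
\ip{v}{\omega\times\omega'}=v\wedge\omega\wedge\omega'\in\ext^7V\cong\R .
\]
For a suitable choice of the last isomorphism, $\hat E\times\hat F$ is a positive multiple of $x(E,F)$ if $E$ and $F$ are transverse. Otherwise it is zero.

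\begin{defi}
Put $R_\ga=\ext^3\ell(\ga)/\norm{\ext^3\ell(\ga)}$. We call $(\xi,R)$ a \emph{limit pair} if there are $y_k\to\infty$ in $V$ and $\ga_k\in\Gamma$ such that $\ga_k^{-1}y_k$ is bounded, $y_k/\abs{y_k}\to\xi$ and $R_{\ga_k}\to R$.
\end{defi}

To describe $R$, write $\ell(\ga_k)=\exp(H_k)\kappa_k$ in polar form. The eigenvalues of $H_k$ are $0$ and $\pm\sigma_i$, where $\sigma_1\ge\sigma_2\ge\sigma_3\ge0$. After passing to a subsequence, exactly $j$ of the $\sigma_i$ tend to infinity, while the others converge, as do $\kappa_k$ and an eigenbasis of $H_k$. By discreteness $j\ge1$. The first $j$ eigenvectors span in the limit an isotropic subspace $e$, and
\begin{equation}\label{image}
V=e\oplus W\oplus Je,\qquad e^\perp=e\oplus W,\qquad\im R=\ext^je\wedge\ext^{3-j}W .
\end{equation}
Here $W=W_+\oplus W_-$, with $W_\pm\subseteq V_\pm$, has signature $(4-j,3-j)$. Thus $e$ is determined by $\im R$. We call $j$ the \emph{type} of $R$. For $E\in\ov\Lambda$, the vector $R\hat E$ is zero or a positive multiple of $\hat E_1$, where $e\subseteq E_1\in\ov\Lambda$. In the second case we write $E_1=RE$. We shall need the following fact.
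\begin{equation}\label{full}
\parbox{0.85\textwidth}{If $E_1\supseteq e$ is an isotropic $3$-plane, then $E_1$ and $JE_1$ lie in $\cI$, and $\hat E_1$ is a positive multiple of $R\hat E$ for some $E\in\cI$.}
\end{equation}
The first statement is clear for $\SO(4,3)$. For $G_2$ we have $\sigma_1=\sigma_2+\sigma_3$, so $j\ge2$, and the case $j=3$ is clear. If $j=2$, the subgroup $\SL_2(\R)$ of the short root $\sigma_3$ preserves $e$ and $Je$ and acts on $W$ as $\SO^\circ(2,1)$. So it is transitive on the isotropic $3$-planes containing $e$, and on those containing $Je$. For the second statement, write $E_1=e\oplus P$ with $P\subset W$. Take $E=\kappa^{-1}(e\oplus h^{-1}P)$, where $\kappa=\lim\kappa_k$ and $h\in\SO(W)$ is the limit of the bounded block of $\exp H_k$.

\begin{defi}
A vector $\xi$ \emph{supports} $E\in\ov\Lambda$ if $\ip{\xi}{\hat E\times\hat F}\ge0$ for all $F\in\ov\Lambda$.
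\end{defi}

This relation is $\ell(\Gamma)$-invariant, and it is unchanged if a vector of $E$ is added to $\xi$.

\begin{lem}\label{ray}
If $(\xi,R)$ is a limit pair, $E\in\Lambda$ and $R\hat E\ne0$, then $\xi$ supports $RE$.
\end{lem}

\begin{proof}
It suffices to consider $F\in\Lambda$ transverse to $RE$. Write $E=V^+(g)$ and $F=V^+(h)$. Choose $\de\in\Gamma$ with $\de V^-(h)$ transverse to $V^-(g)$, and put $\de_m=g^m\de h^{-m}$. Up to scalars, $R_{\de_m}$ converges to the map $\omega\mapsto\ip{\omega}{\hat F}\hat E$.

Let $m=m(k)\to\infty$ so slowly that $q_k=\de_m^{-1}\ga_k^{-1}y_k$ is $o(\abs{y_k})$. Up to scalars, $\ext^3\ell(\ga_k\de_m)$ converges to $\omega\mapsto\ip{\omega}{\hat F}R\hat E$. This map has rank one and non-zero trace. So $\ga_k\de_m$ is pseudohyperbolic for large $k$, and its expanding and contracting subspaces tend to $RE$ and $F$. Evaluating its invariant at $q_k$, we get
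\[
0<\al(\ga_k\de_m)/\abs{y_k}\longrightarrow\ip{\xi}{x(RE,F)} .\qedhere
\]
\end{proof}

The next lemma controls type $1$. Its proof is a connectedness argument.

\begin{lem}\label{type1}
If $(\xi,R)$ is a limit pair of type $1$, then $\xi\in e^\perp$.
\end{lem}

\begin{proof}
Here $S=\SO(4,3)$. Suppose that $e=\R e_0$ with $\ip{\xi}{e_0}>0$. The plane spanned by $\xi$ and $e_0$ contains exactly one other isotropic line $e^*$. Choose $A\in\ell(\Gamma)$ such that neither $Ae$ nor $Ae^*$ is orthogonal to $e$. Then choose $\tau\in\R$ such that $\xi'=A(\xi+\tau e_0)$ satisfies $\ip{\xi'}{e_0}>0$. Let $I$ be the segment from $\xi$ to $\xi'$.

\medskip
\emph{Claim 1. There is an $\ep_0>0$ such that every $F\in\ov\Lambda$ supported by a vector of $I$ either contains $e$ or satisfies $\abs{e_0\wedge\hat F}\ge\ep_0$.}

Otherwise there are $F_m\not\supset e$, supported by $\xi_m\in I$, which converge to some $F_0\supset e$. By \eqref{full} and Zariski density, we can choose finitely many planes $P=RE$, with $E\in\Lambda$ and $P\cap F_0=e$, such that the $\hat P$ span $\im R$. Each $F_m$ is transverse to some isotropic $3$-plane containing $e$, hence to one of these $P$. So we may assume that one $P$ is transverse to all $F_m$.

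By \eqref{sym}, the vector $x_m=x(P,F_m)$ lies in $c(P)+P$ and in $-c(F_m)+F_m$. On the other hand, $c(P)+P$ and $-c(F_0)+F_0$ are disjoint. Indeed, after a motion in $\SO^\circ(W)$ fixing $P$, the matrices of $P$ and $F_0$ differ by the signs of two columns, and then $c(P)=c(F_0)$. Hence $x_m\to\infty$, and the limit directions of $x_m$ lie in $P\cap F_0=e$. But $\xi$ supports $P$ and $\xi_m$ supports $F_m$, so
\[
\ip{\xi}{x_m}\ge0\ge\ip{\xi_m}{x_m}.
\]
This is impossible, as $\ip{\cdot}{e_0}$ is positive on the compact set $I$.

\medskip
\emph{Claim 2. There is an $\ep>0$ such that, for every limit pair $(\xi_1,R_1)$ with $\xi_1\in\R_{>0}I$, the map $e_0\wedge R_1\colon\ext^3V\to\ext^4V$ is zero or has norm at least $\ep$.}

Finitely many $\hat E$ with $E\in\Lambda$ span $\ext^3V$. So $\abs{R_1\hat E}>c$ for some $E=V^+(g)\in\Lambda$, with $c>0$ independent of $R_1$. Every neighbourhood of $E$ in $\Lambda$ also spans $\ext^3V$: apply a high power of $g$ to a finite spanning set of planes transverse to $V^-(g)$. If $e_0\wedge R_1\ne0$, we may therefore assume that $e_0\wedge R_1\hat E\ne0$. Now apply Lemma \ref{ray} and Claim 1 to $R_1E$.

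\medskip
\emph{Claim 3. If $\xi_1=\xi'/\abs{\xi'}$, then $e_0\wedge R_1\ne0$.}

Take a plane $F=R_1E_1$ with $E_1\in\Lambda$. The vector $\xi'$ supports $F$, and it also supports all planes $A(RE)$ with $E\in\Lambda$. As $\times$ is alternating, $\xi'\wedge A\omega\wedge\hat F=0$ for all $\omega\in\im R=e_0\wedge\ext^2W$. Since $V=\R\xi'\oplus Ae\oplus AW$, this gives $\xi'\wedge Ae_0\wedge\hat F=0$. So $F$ contains $Ae$ or $Ae^*$. Being isotropic, it does not contain $e$.

\medskip
Put $\varphi(\ga)=\norm{e_0\wedge R_\ga}$, and let $y_k,\ga_k$ define $(\xi,R)$. Then $\varphi(\ga_k)\to0$. Cover the segment from $y_k$ to $\abs{y_k}\xi'$ by a chain of translates $\ga K$ of a fixed large compact set, starting with $\ga_kK$. Consecutive elements $\ga$ differ by right multiplication with an element of a finite set. So at each step $\varphi$ grows by at most a fixed factor $C$. By Claims 2 and 3, $\varphi>\ep/2$ at the end of the chain when $k$ is large. Hence some element of the chain has $\ep/(2C)\le\varphi\le\ep/2$. As $k\to\infty$, these elements produce a limit pair which contradicts Claim 2.
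\end{proof}

We now prepare the topological argument. Cohomology is \v Cech cohomology with rational coefficients. Let $o$ generate $H^6(S^6)$, where $S^6\subset V$ is the Euclidean unit sphere. Put $\Lm=\Hom(V_-,V_+)\cong\R^{12}$. For $M\in\Lm$, let $H_M$ be the symmetric operator $a+b\mapsto Mb+M^Ta$, where $a\in V_+$ and $b\in V_-$. Define the closed set
\[
\Xi=\{(M,v)\in\Lm\times S^6\mid H_Mv=0,\ (c(M),v)\le0\}.
\]
If $M$ has rank $3$, the only point of $\Xi$ over $M$ is $v=-c(M)/\abs{c(M)}$.

\begin{lem}\label{carrier}
The pull-back of $o$ to $\Lm\times S^6$ is the image of a class
\[
\theta\in H^6\bigl(\Lm\times S^6,\,(\Lm\times S^6)\setminus\Xi\bigr).
\]
\end{lem}

\begin{proof}
By duality it suffices to find a locally finite $12$-cycle in $\Xi$ which has non-zero intersection number with a fibre $\{M\}\times S^6$. The part of $\Xi$ over the matrices of rank at most $1$ is semialgebraic of dimension $10$. Removing it does not change the twelfth Borel--Moore homology group. So we work over the matrices of rank at least $2$, and write $v=a+b$.

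Let $\Xi_0$ be the part of $\Xi$ with $b=0$. For fixed $a\in S^3$ it consists of the maps $V_-\to a^\perp\cap V_+$ of determinant at most $0$. The determinant is a submersion at $3\times3$ matrices of rank $2$. So $\Xi_0$ is a $12$-manifold whose boundary is the part where $M$ has rank $2$. Its interior projects diffeomorphically onto the matrices of rank $3$. This orients $\Xi_0$ and its boundary.

Let $\Xi_1$ be the set of triples $(M,b_0,a)$, where $M$ has rank $2$, $b_0$ is a unit vector of $\ker M$, and $a\in\ker M^T$ has $\abs a\le1$. This is a bundle of $2$-discs over a $10$-manifold. It maps properly to $\Xi$ by $v=a+\sqrt{1-\abs a^2}\,b_0$, and $\partial\Xi_1\to\partial\Xi_0$ is a double covering. Pull back the orientation to $\partial\Xi_1$. It extends to $\Xi_1$, because the inclusion of the circle bundle in the disc bundle is bijective on components and surjective on fundamental groups.

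Then $2[\Xi_0]-[\Xi_1]$ is a cycle. Its intersection number with a fibre over a matrix of rank $3$ is $\pm2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{so43}]
\emph{Step 1: a space at infinity.}
Fix $\omega_0=\sum_{E\in\Lambda}\la_E\hat E$ with positive summable coefficients. For $\ga\in\Gamma$ with polar decomposition $\ell(\ga)=\exp(H)\kappa$, define $\be_\ga\in\Lm$ by $H_{\be_\ga}=\tanh H$. Consider the bounded continuous map
\[
y\longmapsto\Bigl(\sum_\ga\chi(\ga^{-1}y)\be_\ga,\ \sum_\ga\chi(\ga^{-1}y)R_\ga\omega_0,\ \frac y{\abs y}\Bigr)\in\Lm\times\ext^3V\times S^6 .
\]
Let $\cZ(t)$ be the closure of the image of $\{\abs y\ge t\}$, and put $\cZ=\bigcap_t\cZ(t)$. Let $u$ be the projection to $S^6$. The sphere of radius $t$ gives a section of $u$ in $\cZ(t)$, so $u^*o\ne0$ on each $\cZ(t)$. By continuity of \v Cech cohomology,
\begin{equation}\label{nonzero}
u^*o\ne0\quad\text{in }H^6(\cZ).
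\end{equation}

Let $(\be,\omega,\xi)\in\cZ$ be the limit along a sequence $y_k$. After passing to a subsequence, the elements contributing to the sums are $\ga_k\de$, with $\de$ in a fixed finite set, and $(y_k,\ga_k)$ defines a limit pair $(\xi,R)$. The limit of $R_{\ga_k\de}$ is a positive multiple of $R\circ\ext^3\ell(\de)$. It has the same image as $R$, hence the same subspace $e$. This has two consequences.
\begin{itemize}
\item $H_\be$ is $1$ on $e$ and $-1$ on $Je$, and it has norm less than $1$ on $W$.
\item $\omega=\sum_{E\in\Lambda}\la'_ER\hat E$ with all $\la'_E>0$.
\end{itemize}
So $e$, $W$ and the type $j$ are determined by $\be$. Let $\cZ_j$ be the set of points of type $j$. Then $\cZ_1$ is open, $\cZ_3$ is closed, and $e$ is continuous on each $\cZ_j$.

Define continuous functions on $\cZ$ by
\[
\eta=\omega\times\omega_0=\eta_++\eta_-\in V_+\oplus V_-,\qquad z=\eta_+-\be\eta_- .
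\]
By Lemma \ref{ray}, $\ip{\xi}{\eta}$ is a sum of non-negative terms. We have $\eta\in e^\perp=e\oplus W$. The component of $\eta$ in $e$ does not contribute to $z$, so $z\in W_+$.

\medskip
\emph{Step 2: types $2$ and $3$.}
The set $\cZ'=\cZ_3\cup\{(\be,\omega,\xi)\in\cZ_2\mid\xi\in W\}$ is closed. We claim that $\ip z\eta>0$ on $\cZ'$. As $\ip\xi\eta\ge0$, this implies
\begin{equation}\label{avoid}
z\ne0\quad\text{and}\quad\xi\ne-z/\abs z\qquad\text{on }\cZ'.
\end{equation}

In type $3$, the plane $e$ is the graph of $\be$, and $\omega$ is a positive multiple of $\hat e$. Some plane of $\Lambda$ is transverse to $e$. So $\eta\in\la c(\be)+e$ with $\la>0$, and $z=\la c(\be)$. The claim follows.

In type $2$, the space $W$ has signature $(2,1)$. Let $\hat e$ span $\ext^2e$. Each $R\hat E$ has the form $\hat e\wedge p_E$ with $p_E\in W$ isotropic. All $p_E$ lie on the same half of the light cone, since the isotropic $3$-planes containing $e$ form a circle. Hence $\omega=\hat e\wedge p$ with $p\ne0$ and $\ip pp\le0$. The $W$-component $a+b\in W_+\oplus W_-$ of $\eta$ is orthogonal to $p$, so $\abs a\ge\abs b$.

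This component is not zero. Otherwise $\ip\xi\eta=0$, because $\xi\in W$. Then $\ip{\xi}{R\hat E\times\hat F}=0$ for all $E,F\in\Lambda$, and so for all $E,F\in\cI$. By \eqref{full}, $\xi$ is orthogonal to $x(e\oplus P,Je\oplus P')$ for all distinct isotropic lines $P,P'$ of $W$. These vectors span $W$, which contradicts $\xi\ne0$.

Thus $a\ne0$, $z=a-\be b$, and $\ip z\eta=\abs a^2-(\be b,a)>0$. This proves the claim.

\medskip
\emph{Step 3: correcting $\be$.}
We construct a continuous map $M\colon\cZ\to\Lm$ such that
\begin{equation}\label{select}
M\in\be+\Hom(W_-,W_+)\ \text{ on }\cZ,\qquad c(M)=z/\abs z\ \text{ on }\cZ'.
\end{equation}
On $\cZ_3$ put $M=\be$. At a point of type $2$, the map $c$ is an isometry from $\be+\Hom(W_-,W_+)$ onto $W_+$. So \eqref{select} determines $M$ on $\cZ'$, and there $\norm{M-\be}=\bigl|z/\abs z-c(\be)\bigr|$. The right side is continuous and vanishes on $\cZ_3$. Hence $M$ is continuous on $\cZ'$.

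The subspace $\Hom(W_-,W_+)$ of $\Lm$ is the image of the linear map $B\mapsto(1-\be\be^T)B(1-\be^T\be)$. So it is lower semicontinuous on $\cZ$. By Michael's theorem \cite{MIC}, a lower semicontinuous family of closed convex sets over a paracompact space has a continuous selection extending any given one on a closed subset. This extends $M$ to $\cZ$.

Put $\Phi=(M,u)\colon\cZ\to\Lm\times S^6$ and $K=\Phi^{-1}(\Xi)$. Since $H_M=\pm1$ on $e$ and $Je$, its kernel lies in $W$. So a point of $K$ of type at least $2$ would lie in $\cZ'$. There $M$ has rank $3$, and we would get $\xi=-z/\abs z$, contrary to \eqref{avoid}. Hence $K$ is a compact subset of the open set $\cZ_1$. By excision,
\[
\Phi^*\theta\in H^6(\cZ,\cZ\setminus K)\cong H^6(\cZ_1,\cZ_1\setminus K).
\]

\medskip
\emph{Step 4: type $1$.}
Let $\mathcal E$ be the manifold of triples $(e,M,v)$, where $e$ is an isotropic line, $H_M=1$ on $e$, and $v\in S^6$. Let $\Xi'\subset\mathcal E$ and $\theta'\in H^6(\mathcal E,\mathcal E\setminus\Xi')$ be the pull-backs of $\Xi$ and $\theta$. Since $\ker H_M\subset e^\perp$, the set $\Xi'$ lies in the hypersurface $\Sigma=\{v\in e^\perp\}$.

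The Euclidean reflection of $v$ in the hyperplane $e^\perp$ is an involution of $\mathcal E$. It fixes $\Sigma$ pointwise and reverses its normal bundle. By the Thom isomorphism for $\Sigma\subset\mathcal E$, with twisted coefficients, it acts as $-1$ on $H^6(\mathcal E,\mathcal E\setminus\Xi')$. So the restriction of $\theta'$ to $(\Sigma,\Sigma\setminus\Xi')$ equals its own negative, and it vanishes.

By Lemma \ref{type1}, the restriction of $\Phi$ to $\cZ_1$ factors through $\Sigma$. Hence $\Phi^*\theta=0$. By Lemma \ref{carrier} we get $u^*o=0$, which contradicts \eqref{nonzero}.
\end{proof}

\section{The conjecture in dimension at most seven}

It remains to list the possible Levi factors, and to check that the action is affine in those cases where the preceding sections require this.

\begin{thm}\label{main}
Let $N$ be a connected, simply connected nilpotent Lie group with $\dim N\le7$. Then every crystallographic subgroup of $\Aff(N)$ is virtually polycyclic. In particular, the Auslander conjecture holds for $\Aff(\R^7)$.
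\end{thm}

\begin{proof}
Discrete solvable linear groups are polycyclic \cite{MOS}. So let $\Gamma_0\subseteq\Aff(N)$ be crystallographic and not virtually solvable. After conjugation, a maximal reductive subgroup of its Zariski closure lies in $\Aut(N)$, and Theorem \ref{dp} applies. As long as the group meets the radical of its Zariski closure non-trivially, we divide by this intersection using Theorem \ref{dp}(b). We then pass to the faithful quotient and to a subgroup of finite index. Each step lowers the dimension, and the group remains not virtually solvable. We end with a reduced group $\Gamma$ acting on a quotient $X$ of $N$. The module $T$ is a quotient of the Lie algebra $\Ln$ of $N$.

\medskip
\emph{The list.}
By Lemma \ref{red}, the $S$-module $T$ has a zero weight, $n=\dim T<d(S)$, and $S$ has a simple factor $S_1$ of real rank at least $2$. Up to duality and automorphisms, the non-trivial irreducible real modules of dimension at most $7$ of such groups are:
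\begin{itemize}
\item the standard modules of $\SL_d(\R)$ for $3\le d\le7$, and of $\Sp_4(\R)$, $\Sp_6(\R)$ and $\SL_3(\C)$;
\item the symmetric square of $\R^3$, for $\SL_3(\R)$;
\item the standard modules of $\SO(3,2)$, $\SO(3,3)$, $\SO(4,2)$, $\SO(5,2)$, $\SO(4,3)$ and $G_2$.
\end{itemize}
Write $S=S_1S_2$, where $S_2$ is the product of the other factors. Write $T=T_1\oplus T_2$, where $T_2$ is the space of $S_1$-fixed vectors. Recall that $d(S)=2,5,6,9$ for $S=\SL_2(\R)$, $\SL_3(\R)$, $\Sp_4(\R)$, $\SL_4(\R)$ respectively.

Suppose that $S_1=\SL_3(\R)$ and $\dim T_1=6$. Then either $S=S_1$, or $S=S_1\times\SL_2(\R)$ and $T=(\R^3\otimes\R^2)\oplus\one$. Both violate $n<d(S)$. In all other cases $T_1$ is irreducible under $S_1$, and $S_2$ acts trivially on it.

If $\dim T_2=4$, then $S_1=\SL_3(\R)$, $d(S_2)\ge3$, and $T_2$ has a zero weight. This forces $S_2=\SL_3(\R)$ and $T_2=\R^3\oplus\one$. If $\dim T_2\le3$, then $S_2$ is trivial, or $\SL_2(\R)$ acting on $\R^2$ or $\R^2\oplus\one$, or $\SO(2,1)$, or $\SO(3)$. Here $\SL_3(\R)$ is excluded because there would be no zero weight. Imposing our two conditions leaves the following cases.
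\begin{enumerate}
\item The cases of Proposition \ref{easy}(a) and (b).
\item $S=\SL_d(\R)$ with $d=4,5$, and $T$ is the sum of $\R^d$ and a trivial module of dimension at least $2$; or $S=\SO(4,2)$ and $T=\R^{4,2}\oplus\one$.
\item $S=S_1\times\SO(2,1)$ and $T=\R^d\oplus\R^{2,1}$, with $S_1=\SL_3(\R)$, $\SL_4(\R)$ or $\Sp_4(\R)$.
\item $S=\SL_4(\R)\times\SO(3)$ and $T=\R^4\oplus\R^3$.
\item $S=\SO(3,3)$ and $T=\R^{3,3}\oplus\one$.
\item $S=\SO(5,2)$, $\SO(4,3)$ or $G_2$, and $T$ is irreducible of dimension $7$.
\end{enumerate}
Case (1) is excluded by Proposition \ref{easy}.

\medskip
\emph{Passage to affine actions.}
In the other cases $n\ge6$. So $S$ is also the Levi factor for $\Gamma_0$, and $\Ln\cong T$ or $\Ln\cong T\oplus\one$. Write $\Ln=T_1\oplus\Ln_2$, where $\Ln_2$ is the subalgebra fixed by $S_1$. A simple factor acting non-trivially on $\Ln$ acts non-trivially on $\Ln/[\Ln,\Ln]$. Hence $[\Ln,\Ln]\subseteq\Ln_2$ and $[T_1,\Ln_2]\subseteq T_1\cap\Ln_2=0$.

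If $\dim T_1\ge4$, then $\dim\Ln_2\le3$, so $[\Ln_2,\Ln_2]$ is central. By the Jacobi identity $[T_1,T_1]$ is central too. So $N$ has class at most $2$, and $\Aff(N)$ acts affinely in exponential coordinates; compare \cite[Section 3]{BDD}. In case (2), Proposition \ref{central} now applies to $\Gamma_0$ itself and gives a contradiction. In the other cases with $\dim T_1\ge4$ we have $n=7$, so $X=N$ is an affine space.

The only case with $\dim T_1=3$ is (3) with $S_1=\SL_3(\R)$. Applying the above remark to both factors, we see that $S$ acts trivially on $[\Ln,\Ln]$. Since $\ext^2\Ln$ has no invariants, $\Ln$ is abelian. If $X\ne N$, then by Theorem \ref{dp}(b) $X$ is the quotient of $\R^7$ by a one-dimensional normal unipotent subgroup. This subgroup commutes with $S$, so by Schur's lemma it consists of translations. Again $X$ is an affine space on which $G$ acts affinely.

\medskip
\emph{Conclusion.}
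Cases (3), (4) and (5) are now excluded by Propositions \ref{so21}, \ref{so3} and \ref{so33}. In case (6), irreducibility and the eigenvalue condition of Lemma \ref{red} show that $\ell(\Gamma)$ is a Zariski dense subgroup of $S$. The group $\SO(5,2)$ is excluded by the theorem of \cite{AMS2} that an affine crystallographic group whose linear part preserves a form of signature $(p,2)$ is virtually solvable. The groups $\SO(4,3)$ and $G_2$ are excluded by Proposition \ref{so43}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS1} H. Abels, G. A. Margulis, G. A. Soifer, \emph{On the Zariski closure of the linear part of a properly discontinuous group of affine transformations}, J. Differential Geom. \textbf{60} (2002), 315--344.

\bibitem{AMS2} H. Abels, G. A. Margulis, G. A. Soifer, \emph{The linear part of an affine group acting properly discontinuously and leaving a quadratic form invariant}, Geom. Dedicata \textbf{153} (2011), 1--46.

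\bibitem{AMS3} H. Abels, G. A. Margulis, G. A. Soifer, \emph{The Auslander conjecture for dimension less than 7}, arXiv:2011.12788.

\bibitem{AUS} L. Auslander, \emph{The structure of complete locally affine manifolds}, Topology \textbf{3} (1964), suppl. 1, 131--139.

\bibitem{BAU} O. Baues, \emph{Infra-solvmanifolds and rigidity of subgroups in solvable linear algebraic groups}, Topology \textbf{43} (2004), 903--924.

\bibitem{BE1} Y. Benoist, \emph{Une nilvari\'et\'e non affine}, J. Differential Geom. \textbf{41} (1995), 21--52.

\bibitem{BE2} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. \textbf{7} (1997), 1--47.

\bibitem{BDD} D. Burde, K. Dekimpe, S. Deschamps, \emph{The Auslander conjecture for NIL-affine crystallographic groups}, Math. Ann. \textbf{332} (2005), 161--176; arXiv:math/0409476.

\bibitem{DE} K. Dekimpe, \emph{Any virtually polycyclic group admits a NIL-affine crystallographic action}, Topology \textbf{42} (2003), 821--832.

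\bibitem{DP} K. Dekimpe, N. Petrosyan, \emph{Crystallographic actions on contractible algebraic manifolds}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2765--2786; arXiv:1007.2749.

\bibitem{FG} D. Fried, W. M. Goldman, \emph{Three-dimensional affine crystallographic groups}, Adv. Math. \textbf{47} (1983), 1--49.

\bibitem{MA1} G. A. Margulis, \emph{Free completely discontinuous groups of affine transformations}, Dokl. Akad. Nauk SSSR \textbf{272} (1983), 785--788.

\bibitem{MA2} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, Berlin, 1991.

\bibitem{MIC} E. Michael, \emph{Continuous selections. I}, Ann. of Math. \textbf{63} (1956), 361--382.

\bibitem{MIL} J. Milnor, \emph{On fundamental groups of complete affinely flat manifolds}, Adv. Math. \textbf{25} (1977), 178--187.

\bibitem{MOS} G. D. Mostow, \emph{On the fundamental group of a homogeneous space}, Ann. of Math. \textbf{66} (1957), 249--255.

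\bibitem{TO} G. Tomanov, \emph{Properly discontinuous group actions on affine homogeneous spaces}, Proc. Steklov Inst. Math. \textbf{292} (2016), 260--271.

\end{thebibliography}

\end{document}
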